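# Rigid holomorphic geometric structures and the fundamental group of manifolds with trivial canonical bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that a compact complex manifold with trivial canonical bundle and a rigid holomorphic geometric structure of affine type has infinite fundamental group. We prove this in dimension at most four, and construct simply connected counterexamples in every dimension at least five. For holomorphic affine connections we prove the conjecture in all dimensions.

## 1. Introduction

Manifolds are connected and of positive dimension, and $a(M)$ denotes the algebraic dimension. The following is part of [BD2, Conjecture 1.2]; see also [BCDG].

**Conjecture.** *A compact complex manifold $M$ with trivial canonical bundle and a rigid holomorphic geometric structure of affine type has infinite fundamental group.*

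The best previous results are these.

- Dumitrescu [Du] proved it for Kähler manifolds, and Biswas–Dumitrescu [BD2] for holomorphic Riemannian metrics.
- Biswas–Cao–Dumitrescu–Guenancia [BCDG, Theorem D] proved it for Fujiki manifolds, for threefolds, and when $a(M)\le 1$. They showed that a simply connected counterexample is a non-isotrivial torus fibration, and conjectured that no such fibration exists.
- Biswas–Dumitrescu [BD1, Theorem 1.3] excluded simply connected counterexamples for which $TM$ is semistable for some Gauduchon metric, or for which $h^0(TM)=h^0(\Omega^1_M)$.
- Dumitrescu–McKay [DM] conjectured that no compact manifold with finite fundamental group has a holomorphic affine connection, and proved this when $a(M)=0$.

Call a group *linearly finite* if all its finite-dimensional complex representations have finite image. Finite groups are linearly finite.

**Theorem A.** *Let $M$ be a compact complex $n$-fold with a rigid holomorphic geometric structure of affine type. Assume that $K_M$ has a flat holomorphic connection (for example, $K_M$ is trivial) and that $\pi_1(M)$ is linearly finite. Then:*

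1. *$2\le a(M)\le\binom{n-a(M)}2$. In particular $n\ge5$ and $a(M)\le n-3$.*
2. *$M$ has no holomorphic affine connection.*
3. *$TM$ is not semistable for any Gauduchon metric.*
4. *Some finite étale cover $M'$ satisfies $h^0(TM')\ge h^0(\Omega^1_{M'})+6$. If $\pi_1(M)$ is finite, this holds for the universal cover.*

Thus the Conjecture holds for $n\le 4$, with a stronger conclusion. Parts (3) and (4) contain the results of [BD1] quoted above. Part (2) proves the Dumitrescu–McKay conjecture on affine connections when the canonical bundle is trivial:

**Corollary B.** *If a compact complex manifold with trivial, or just flat, canonical bundle has a holomorphic affine connection, then its fundamental group has a linear representation with infinite image.*

For general structures the Conjecture is false.

**Theorem C.** *For every $n\ge5$ there is a simply connected compact complex $n$-fold $M$ with trivial canonical bundle and $a(M)=2$ that carries a rigid holomorphic geometric structure of affine type. For $n=5$ one can take $h^0(TM)=6$ and $h^0(\Omega^1_M)=0$.*

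So the bounds $n\ge5$ and $a(M)\ge2$, and the constant $6$, are optimal. The cover in Theorem A(4) is also necessary. Section 7 gives a sixfold with finite fundamental group and $h^0(TM)=h^0(\Omega^1_M)=0$. Hence [BD1, Theorem 1.3(2)] must be read as a statement about simply connected manifolds, which is the case its proof treats.

## 2. Definitions and quoted results

Let $D^k$ be the group of $k$-jets of automorphisms of $(\mathbb C^n,0)$, and let $R^k(M)$ be the bundle of $k$-frames. A *geometric structure of affine type* of order $k$ is a holomorphic equivariant map from $R^k(M)$ to an affine $D^k$-variety. Such a variety embeds equivariantly in a representation $W$. We therefore regard a structure $\phi$ as a section of a *natural vector bundle* $R^k(M)\times_{D^k}W$.

Let $\mathrm{Is}^l_x(\phi)$ be the group of $(k+l)$-jets of germs of biholomorphisms $f$ fixing $x$ such that $f^*\phi\equiv\phi \bmod \mathfrak m_x^{l+1}$. Following Gromov [Gr], and as in [BCDG, Definition 2.2], $\phi$ is *rigid* if for some $l$ the map $\mathrm{Is}_x^{l+1}\to \mathrm{Is}^l_x$ is injective for all $x$. Local automorphisms are then determined by a finite jet. Affine connections are rigid and of affine type. Adjoining tensors to a rigid structure gives a rigid structure.

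We use the following results.

**(G1)** The local Killing fields of a rigid holomorphic structure form a local system of finite rank ([Gr]; see [BCDG, §2]).

**(G2)** Let $\phi^{(s)}:R^{k+s}(M)\to W^{(s)}$ be the $s$-jet of a rigid holomorphic structure. For large $s$ there is a nonempty open subset of $M$ over which every vector in $\ker d\phi^{(s)}$ projects to the value of a local Killing field. This is Gromov's Frobenius theorem ([Gr, §1.6]; see also [CQ]).

**(CP)** If $X$ is a projective manifold with $K_X$ pseudoeffective, every torsion-free quotient of $(\Omega^1_X)^{\otimes m}$ has pseudoeffective determinant [CP, Theorems 1.2 and 1.3].

**(Gu)** If $\Sigma$ is a projective variety with canonical singularities and ample $K_\Sigma$, its tangent sheaf is polystable with respect to $K_\Sigma$ [Gu, Theorem A].

**(St)** Holomorphic forms on the smooth locus of a space with quotient singularities extend to every resolution [St, §1].

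## 3. A torus fibration over a base of general type

Let $(M,\phi)$ be as in Theorem A. By inducing representations, we see that finite-index subgroups of $\pi_1(M)$ are linearly finite. So every finite cover has $b_1=0$. The monodromies of $K_M$ and of the sheaf of Killing fields are finite. After passing to a finite Galois cover (the universal cover if $\pi_1(M)$ is finite), we may assume:

$(*)$ *$K_M$ is trivial, $b_1(M)=0$, and every germ of Killing field extends to $M$.*

We assume $(*)$ in Sections 3–5. Proposition 3.1 parallels [BCDG, Theorem 5.1]. We prove it because our hypothesis is weaker, and we allow finite stabilizers. The main new point is Proposition 3.2.

**Proposition 3.1.** *For some $g\geq 0$, the torus $G=\mathbb R^{2g}/\mathbb Z^{2g}$ acts effectively on $(M,\phi)$, with finite stabilizers, and its orbits are complex tori. There are $G$-invariant meromorphic functions $u_1,\dots,u_q$ whose differentials have generic rank $d=n-g$, and a holomorphic tensor $\tau\ne0$ such that every $u_i\tau$ is holomorphic.*

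*Proof.* Adjoin to $\phi$ a basis of its Killing algebra. The new structure, still denoted by $\phi$, satisfies $(*)$. Its Killing algebra $\mathfrak a$ is the centre of the old one, so it is abelian. We let the additive group $\mathfrak a$ act by flows. Let $g$ be the maximal complex dimension of an orbit.

*Step 1: invariants* (compare [Du]). Choose $s$ as in (G2), put $D=D^{k+s}$, and let $Z$ be the Zariski closure of the image of $\phi^{(s)}$. It is an irreducible affine $D$-variety. By Rosenlicht's theorem there are $f_1,\dots,f_q\in\mathbb C(Z)^D$ whose differentials cut out the tangent space to the orbit at a general point.

The functions $f_i\circ\phi^{(s)}$ descend to $\mathfrak a$-invariant meromorphic functions $u_i$ on $M$. At a general point $x$, a tangent vector is killed by all $du_i$ exactly when it has a lift in $\ker d\phi^{(s)}$. By (G2), $u=(u_i)$ has generic rank $n-g$.

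The ideal $\{h\in\mathbb C[Z]: hf_i\in\mathbb C[Z]\text{ for all }i\}$ is nonzero and $D$-stable. It therefore contains an irreducible finite-dimensional submodule $R$. The unipotent radical of $D$ acts trivially on $R$, so $R^*$ is a submodule of a tensor representation of $\mathrm{GL}_n$. The equivariant map
$$\xi\longmapsto\big(h\mapsto h(\phi^{(s)}(\xi))\big)\in R^*$$
is a nonzero holomorphic tensor $\tau$. Replacing $h$ by $hf_i$ shows that $u_i\tau$ is holomorphic.

*Step 2: a compact orbit.* Let $U$ be the dense Zariski open set where $u$ is holomorphic of rank $d$ and the orbits have dimension $g$. It is invariant. The orbits in $U$ are the components of the fibres of $u|_U$, so they are embedded submanifolds.

Let $\Omega$ trivialize $K_M$. An automorphism multiplies $\Omega$ by a constant and preserves total volume, so it preserves the measure $|\Omega|^2$. By Poincaré recurrence, some $x\in U$ is recurrent under $\exp X$ for every $X$ in a real basis of $\mathfrak a$. Its orbit $O$ is a quotient group of $\mathfrak a$, hence the product of a compact torus and some $\mathbb R^j$. Recurrence forces each basis vector to project to zero in $\mathbb R^j$. Thus $O$ is compact.

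*Step 3: the periods are Killing fields.* Choose $X_1,\dots,X_g\in\mathfrak a$ spanning $T_xO$. Choose a small $d$-dimensional ball $\Delta\subset U$ through $x$, transverse to the orbits, on which $u$ is injective. The map
$$e:\Delta\times\mathbb C^g\to M,\qquad e(t,z)=\exp\Big(\sum z_jX_j\Big)t,$$
is a local biholomorphism. The stabilizer of $x$ in $\mathbb C^g$ is a lattice.

Let $\lambda_0$ be an element of this lattice. After shrinking $\Delta$, inverting $e$ near $(x,\lambda_0)$ gives holomorphic maps $t',\lambda$ with $e(t'(t),\lambda(t))=t$ and $\lambda(x)=\lambda_0$. Applying $u$ gives $t'(t)=t$. Hence
$$S_c(t,z)=(t,z+c\lambda(t))$$
satisfies $e\circ S_c=e$, and so preserves $e^*\phi$, for all $c\in\mathbb Z$.

In the coordinate frame, $e^*\phi$ is a $W$-valued function of $t$ alone. The $k$-jet of $S_c$ depends polynomially on $c$ and has Jacobian determinant $1$. So the value of $S_c^*e^*\phi$ at each point is polynomial in $c$. It is constant on $\mathbb Z$, hence on $\mathbb C$. Therefore $\lambda(t)\cdot\partial_z$ is Killing, and it equals $e^*Y$ for some $Y\in\mathfrak a$. The map $\exp Y$ is the identity on an open set, hence on $M$.

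Doing this for a basis of the lattice gives an action of $G=\mathbb R^{2g}/\mathbb Z^{2g}$. It is simply transitive on $O$, hence effective.

*Step 4: finite stabilizers.* By real analyticity, $G$ acts locally freely on a dense open set. There its orbits have the same tangent spaces as the $\mathfrak a$-orbits, by the choice of $g$. By continuity, every smooth $G$-invariant function is $\mathfrak a$-invariant. Such functions separate $G$-orbits, so the $G$-orbits and the $\mathfrak a$-orbits coincide everywhere.

Suppose a circle in $G$, with generator $Y$, fixes a point $y$. In suitable holomorphic coordinates at $y$ we have $Y=2\pi i\sum m_jw_j\partial_{w_j}$, with some $m_j\neq0$. A nearby point $y'\ne y$ on the $w_j$-axis is not fixed by the circle. It tends to $y$ under the flow of $iY$ or $-iY$, so $y\in Gy'$. This is impossible, because stabilizers of an abelian group are constant along orbits. Thus all stabilizers are finite. ∎

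### Notation

Put $V=\mathrm{Lie}(G)\otimes\mathbb C=\mathbb C^{2g}$. We write $X$ both for an element of $V$ and for the holomorphic vector field it induces. These fields span a subbundle $\mathcal V\subset TM$ of rank $g$. Put
$$N=TM/\mathcal V,\qquad F_y=\{X\in V:X(y)=0\}.$$
Since $F_y$ contains no nonzero real vector, we obtain a $G$-invariant holomorphic *period map*
$$p:M\to\mathcal D=\{F\in \mathrm{Gr}(g,V):F\cap\overline F=0\},\qquad y\mapsto F_y .$$
We have $d\ge1$, since $b_1(M)=0$ prevents $M$ from being a torus.

The orbits form a holomorphic foliation with compact leaves and finite holonomy. So $B=M/G$ is a normal compact complex space, locally isomorphic to $N_y/G_y$. Let $\pi:M\to B$ be the projection. The $u_i$ descend, so $B$ is Moishezon.

The group $G_y$ acts faithfully on $T_yM$ and trivially on $\mathcal V_y$. It also preserves $\Omega$: the character of $\mathfrak a$ on $\mathbb C\Omega$ is holomorphic and unitary, hence trivial. Thus $G_y\subset \mathrm{SL}(N_y)$. It follows that the set $B^\circ$ of free orbits has complement of codimension at least two. Over $B^\circ$, $\pi$ is a holomorphic submersion and a smooth principal $G$-bundle, and $N=\pi^*TB^\circ$.

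Write $p=\bar p\circ\pi$. Let $E$ be the pullback by $\bar p$ of the universal quotient bundle, and put $L=\det E$. Then $E$ is globally generated and $\mathcal V=\pi^*E$. Since $K_M$ is trivial and the fibres are compact and connected, $K_{B^\circ}\cong L|_{B^\circ}$.

Fix a resolution $\nu:\widetilde B\to B$ with $\widetilde B$ projective. By (St),
$$K_{\widetilde B}=\nu^*L+(\text{an effective exceptional divisor}).\tag{1}$$

**Proposition 3.2.** *$L$ is big. Hence $\bar p$ is generically finite onto its image, and $\ker dp_y=\mathcal V_y$ for general $y$.*

*Proof.* Using $TM\cong\Omega^{n-1}_M$, view $\tau$ as a section of some $(\Omega^1_M)^{\otimes m}$. Over $B^\circ$ this bundle has a filtration by subbundles with graded pieces of the form
$$\pi^*\big((\Omega^1_{B^\circ})^{\otimes j}\otimes(E^*)^{\otimes(m-j)}\big).$$
Moreover $E^*$ is a subbundle of the trivial bundle $V^*\otimes\mathcal O$. Take the leading term of $\tau$ for this filtration, and then a nonzero component in $(V^*)^{\otimes(m-j)}$. This gives a nonzero section $\eta$ of $(\Omega^1_{B^\circ})^{\otimes j}$ such that all $u_i\eta$ are holomorphic.

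On $\widetilde B$, the tensors $\eta$ and $u_i\eta$ are meromorphic, since they are sections of the reflexive hull of $\nu_*\big((\Omega^1_{\widetilde B})^{\otimes j}\big)$. Their poles are exceptional. Let $H\subset(\Omega^1_{\widetilde B})^{\otimes j}$ be the saturated rank-one subsheaf determined by $\eta$. It is a line bundle. For some effective exceptional divisor $\Theta$, both $\eta$ and all $u_i\eta$ are sections of $H+\Theta$. As $u$ has rank $d$, the bundle $H+\Theta$ is big.

By (1), $K_{\widetilde B}$ is effective. By (CP), $cK_{\widetilde B}-H$ is pseudoeffective, where $c=jd^{j-1}$. Therefore $cK_{\widetilde B}+\Theta$ is big. By (1) and the normality of $B$, sections of its multiples are sections of the corresponding multiples of $cL$. So $L$ is big. ∎

Let $B\to\Sigma\to \mathrm{Gr}(g,V)$ be the Stein factorization of $\bar p$. Then $\Sigma$ is normal and projective, $B\to\Sigma$ is bimeromorphic, and $L$ is the pullback of an ample bundle $L_\Sigma$.

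Choose a Zariski open set $\Sigma^*\subset\Sigma$, with complement of codimension at least two, whose preimage in $B$ lies in $B^\circ$ and maps isomorphically to $\Sigma^*$. Then $K_\Sigma=L_\Sigma$, and (1) shows that $\Sigma$ has canonical singularities. Let $M^*\subset M$ be the preimage of $\Sigma^*$.

**Corollary 3.3.**

(a) *Every holomorphic vector field on $M$ is a section of $\mathcal V$.*

(b) *A holomorphic endomorphism of $N$ that vanishes at a point of $M^*$ is zero.*

(c) *A holomorphic one-form on $M$ that vanishes on one space $\mathcal V_y$ is zero.*

(d) *$a(M)=d\ge2$.*

*Proof.* Sections of $N$ and $\mathcal End\,N$ descend over $\Sigma^*$. By reflexivity they extend to sections of $T_\Sigma$ and $\mathcal End\,T_\Sigma$. By (Gu),
$$T_\Sigma=\bigoplus\mathcal S_i\otimes\mathbb C^{n_i},$$
where the $\mathcal S_i$ are pairwise non-isomorphic stable reflexive sheaves of the same negative slope. So $T_\Sigma$ has no nonzero section, and its endomorphisms are tuples of constant matrices. This proves (a) and (b).

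(c) Let $\theta$ be such a form. The functions $\theta(X)$, $X\in V$, are constant, hence zero. Thus $\theta$ comes from a form on $B^\circ$. By (St) this form extends to the projective manifold $\widetilde B$, so it is closed. Since $b_1(M)=0$, $\theta$ is the differential of a holomorphic function, and so $\theta=0$.

(d) If $d=1$, then $B=B^\circ$, and a nonzero section of $K_B=L$ contradicts (c). So $d\ge 2$.

Represent a class in $H^2(M,\mathbb R)$ by a closed $G$-invariant form $\omega$. For $X,Y\in\mathrm{Lie}(G)$ the form $i_X\omega$ is closed, so it equals $dh$ for a real function $h$. The function $\omega(X,Y)=Yh$ is constant on each orbit, and it vanishes where $h$ is maximal on that orbit. So every class restricts to zero on every orbit.

The orbits are Kähler. Hence a divisor of $M$ either contains a given orbit or misses it. Applying this to polar divisors shows that meromorphic functions are constant on general orbits. Thus $a(M)=d$. ∎

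## 4. Proof of Theorem A(1), (3) and (4)

The next lemma uses the standard exhaustion function of the flag domain $\mathcal D$.

**Lemma 4.1.** *Let $S\subset\mathcal D$ be a compact irreducible subvariety. Put*
$$V_0=\bigcap_{F\in S}F,\qquad V_1=\sum_{F\in S}F,\qquad r_0=g-\dim V_0,\qquad r_1=\dim V_1-g.$$
*Then $\dim S\le\binom{r_i}2$ for $i=0,1$.*

*Proof.* For a basis $f_1,\dots,f_g$ of $F\in\mathcal D$, set
$$\psi(F)=\log\|f_1\wedge\dots\wedge f_g\|^2-\log|\det(f_1,\dots,f_g,\bar f_1,\dots,\bar f_g)|.$$
This is independent of the basis. Let $F$ be a point where $\psi|_S$ is maximal. Near $F$ use the chart in which a matrix $A$ corresponds to the span of the vectors $f_i+\sum_jA_{ji}\bar f_j$.

In this chart the first term of $\psi$ is strictly plurisubharmonic. The second is, up to a constant,
$$-\log|\det(1-A\bar A)|=\sum_{i,j}A_{ij}\overline{A_{ji}}+O(|A|^4).$$

Let $r=r_0$ or $r_1$. Choose the basis so that $f_{r+1},\dots,f_g$ span $V_0$ in the first case, and so that $\bar f_1,\dots,\bar f_r$ span $V_1\cap\overline F$ in the second. Then $S$ lies in the space of matrices whose last $g-r$ columns, respectively rows, vanish.

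Inside this space impose the $\binom r2$ equations $A_{ij}=A_{ji}$ for $i<j\le r$. On the resulting subspace $\Pi$ the quadratic term above is $\sum_{i,j\le r}|A_{ij}|^2$. So $\psi|_\Pi$ is strictly plurisubharmonic near $0$. By the maximum principle, $0$ is isolated in $S\cap\Pi$. Hence $\dim S\le\binom r2$. ∎

From now on $V_0,V_1,r_0,r_1$ refer to $S=p(M)$. By Proposition 3.2 and Corollary 3.3(d), $\dim S=d=a(M)\ge2$. Since $r_i\le g=n-d$, the lemma gives **(1)**. It also gives $r_0,r_1\ge3$.

The space $V/V_0$ embeds in $H^0(M,TM)$. A holomorphic one-form $\theta$ defines a linear form $X\mapsto\theta(X)$ on $V$ that kills every $F_y$. By Corollary 3.3(c), this embeds $H^0(M,\Omega^1_M)$ in $(V/V_1)^*$. Thus
$$h^0(TM)-h^0(\Omega^1_M)\ge\dim V_1-\dim V_0=r_0+r_1\ge6,$$
which is **(4)**.

By Corollary 3.3(a), $\mathcal V$ is the span of all global vector fields. It is therefore invariant under deck transformations, and descends to the original manifold. The bundle $\det\mathcal V=p^*\mathcal O(1)$ has a metric whose curvature is semipositive and not identically zero. So $\mathcal V$ has positive degree for every Gauduchon metric. The tangent bundle has degree zero, because the canonical bundle is torsion. This proves **(3)**.

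## 5. Proof of Theorem A(2)

Suppose that $M$ has a holomorphic affine connection $\nabla$. After symmetrizing, it is torsion-free. Apply Sections 3 and 4 with $\phi=\nabla$.

For $X\in V$ put
$$\mu(X)=\nabla X=\nabla_X-\mathcal L_X\in H^0(M,\mathcal End\,TM).$$
The fields in $V$ commute and preserve $\nabla$, so $\mathcal L_Y\mu(X)=0$ for all $X,Y\in V$.

If $Y\in F_y$, then $\mu(Y)_y$ is the linear part of $Y$ at its zero $y$. Consequently
$$[\mu(Y)_y,\mu(X)_y]=0\qquad(Y\in F_y,\ X\in V).\tag{2}$$
Extend $Y$ to a local section of the bundle $F=\ker(V\otimes\mathcal O\to TM)$, and differentiate the identity saying that its image in $TM$ vanishes. This gives
$$\mu(Y)_y\,\xi=-dp_y(\xi)(Y)\in V_1/F_y\qquad(Y\in F_y,\ \xi\in T_yM).\tag{3}$$
By Proposition 3.2 it follows that, for general $y$,
$$\bigcap_{Y\in F_y}\ker\mu(Y)_y=\mathcal V_y.\tag{4}$$

Let $\mathcal W\subset\mathcal V$ be the subbundle with fibres $V_1/F_y$. Then $\mathcal V/\mathcal W=(V/V_1)\otimes\mathcal O$.

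**Lemma 5.1.** *$\mathcal W$ is parallel.*

*Proof.* By (2) and (4), every $\mu(X)$ preserves $\mathcal V$. So it induces an endomorphism of $N$.

Let $y\in M^*$ and $Y\in F_y$. By (3), the endomorphism of $N$ induced by $\mu(Y)$ vanishes at $y$. By Corollary 3.3(b) it vanishes identically, so $\nabla Y$ takes values in $\mathcal V$.

Modulo $\mathcal W$, $\nabla Y$ is then a holomorphic one-form with values in the vector space $V/V_1$. It vanishes at $y$ by (3), hence identically by Corollary 3.3(c). Thus $\nabla Y$ takes values in $\mathcal W$. The spaces $F_y$ with $y\in M^*$ span $V_1$, and $V_1$ generates $\mathcal W$. ∎

Let $C\subset\Sigma^*$ be a smooth complete intersection curve. Its preimage $M_C\to C$ is a principal $G$-bundle. For a $G$-equivariant bundle $\mathcal S$ on $M$, let $\deg\mathcal S$ be the degree of the smooth complex bundle $(\mathcal S|_{M_C})/G$ on $C$. In particular
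$$\deg N=-K_\Sigma\cdot C<0.$$

**Lemma 5.2.** *There is $X_0\in V$ such that, for every $G$-equivariant holomorphic bundle $\mathcal S$ on $M$ with an invariant holomorphic connection $\nabla^{\mathcal S}$,*
$$\deg\mathcal S=\operatorname{tr}\big(\nabla^{\mathcal S}_{X_0}-\mathcal L_{X_0}\big).$$

*Proof.* Let $\vartheta$ be a principal connection form on $M_C\to C$. Its curvature $d\vartheta$ descends to $C$. Set $X_0=\frac1{2\pi i}\int_Cd\vartheta\in V$.

Taking determinants, we may assume that $\mathcal S$ has rank one. Then $m(X)=\nabla^{\mathcal S}_X-\mathcal L_X$ is a holomorphic function on $M$, hence a constant. It depends linearly on $X\in V$.

On $M_C$, the smooth connection $\nabla^{\mathcal S}+\bar\partial-m(\vartheta)$ is invariant and agrees with the Lie derivative along the orbits. So it descends to $C$. Its curvature is $\rho-m(d\vartheta)$, where $\rho$ is the curvature of $\nabla^{\mathcal S}$. Thus $\rho|_{M_C}$ is a $(2,0)$-form pulled back from a curve, and it vanishes. The Chern–Weil formula now gives $\deg\mathcal S=m(X_0)$. ∎

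The eigenvalues of $\mu(X_0)$ are constant, since $M$ is compact. This endomorphism preserves $\mathcal W$ and $\mathcal V$. Hence the bundles
$$TM,\qquad \mathcal W,\qquad Q=TM/\mathcal W,\qquad \mathcal V/\mathcal W,\qquad N$$
split into $G$-invariant holomorphic generalized eigenbundles. We indicate the eigenvalue by a subscript $\alpha$.

By Lemma 5.1, $\nabla$ induces invariant holomorphic connections on $\mathcal W$ and $Q$. By projection it induces such connections on their direct summands $\mathcal W_\alpha$ and $Q_\alpha$. On these summands the operator in Lemma 5.2 is the one induced by $\mu(X_0)$. Therefore
$$\deg\mathcal W_\alpha=\alpha\operatorname{rk}\mathcal W_\alpha,\qquad \deg Q_\alpha=\alpha\operatorname{rk}Q_\alpha.\tag{5}$$

On the trivial bundle $\mathcal V/\mathcal W$, the endomorphism $\mu(X_0)$ is a constant matrix. So $(\mathcal V/\mathcal W)_\alpha$ is equivariantly trivial, and $\deg Q_\alpha=\deg N_\alpha$.

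Since $\deg N<0$, we can fix $\alpha$ with $\deg N_\alpha<0$. By (5), $\alpha$ is a negative real number. On the other hand $\mathcal W_\alpha$ is an equivariant holomorphic quotient of $V_1\otimes\mathcal O$, so its degree is nonnegative. By (5), $\mathcal W_\alpha=0$.

For $Y\in F_y$, equations (2) and (3) show that $\mu(Y)_y$ maps $(TM)_{\alpha,y}$ into $\mathcal W_{\alpha,y}=0$. By (4), $(TM)_\alpha\subset\mathcal V$. Hence $N_\alpha=0$, contradicting $\deg N_\alpha<0$.

This completes the proofs of Theorem A and Corollary B. ∎

## 6. The counterexamples

### 6.1. Rigid structures on torus fibrations

**Proposition 6.1.** *Let $\pi:M\to B$ be a proper holomorphic submersion whose fibres are complex tori. Assume that $B$ is projective and $K_B$ is ample. Then $M$ has a rigid holomorphic geometric structure of affine type.*

*Proof.* We construct rigid structures locally over $B$, and then globalize them using pluricanonical forms.

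*Step 1: a Wronskian.* Over a small coordinate ball $\Delta$ around a point of $B$, the fibration is the quotient of $\Delta\times\mathbb C^g$ by the group generated by translations
$$(t,z)\mapsto(t,z+\lambda_i(t)),\qquad 1\le i\le2g.$$
Let $\mathcal H$ be the vector space of functions spanned by the coordinates $t_j,z_j$ and all components of the $\lambda_i$. The deck transformations preserve $\mathcal H$ and act unipotently on it. Let $v_1,\dots,v_q$ be a basis of $\mathcal H$.

Every element of $\mathcal H$ has the form $\sum a_jz_j+h(t)$, with $h$ in a fixed finite-dimensional space. Hence, after shrinking $\Delta$, the $r$-jets of the $v_i$ are linearly independent at every point for all sufficiently large $r$. Cover $B$ by finitely many such balls, and fix one $r\ge1$ that works for all of them.

Let $J^{r+1}$ be the natural vector bundle of $(r+1)$-jets of functions on $M$. By unipotence,
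$$w_\Delta=j^{r+1}v_1\wedge\dots\wedge j^{r+1}v_q$$
descends to a holomorphic section of $\bigwedge^qJ^{r+1}$ over $\pi^{-1}(\Delta)$.

*Step 2: if $f$ fixes $x\in\pi^{-1}(\Delta)$ and $f^*w_\Delta\equiv w_\Delta \bmod\mathfrak m_x^{l+1}$, then $j_x^rf$ determines $j_x^{r+1+l}f$.*

Work in the coordinates $(t,z)$ near $x$. Since the $r$-jets of the $v_i$ are independent, for each multi-index $\gamma$ of length $r+1$ there is an operator with holomorphic coefficients
$$P_\gamma=\partial^\gamma-\sum_{|\beta|\le r}c_{\gamma\beta}\,\partial^\beta$$
that kills all $v_i$. View $P_\gamma$ as a linear form on $J^{r+1}$. Its contraction with $w_\Delta$ is zero. Contracting it with $f^*w_\Delta$ therefore gives
$$\sum_i(-1)^{i-1}P_\gamma(v_i\circ f)\bigwedge_{j\ne i}j^{r+1}(v_j\circ f)\equiv0 \mod\mathfrak m_x^{l+1}.$$
The wedge products here are independent at $x$. Hence $P_\gamma(v_i\circ f)\in\mathfrak m_x^{l+1}$ for all $i$ and $\gamma$.

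Differentiate these relations up to $l$ times. Inductively, all derivatives of $v_i\circ f$ at $x$ of order at most $r+1+l$ are expressed in terms of those of order at most $r$, by formulas independent of $f$. Since $\mathcal H$ contains the coordinates, the assertion follows.

*Step 3: globalization.* Let $\mathcal J$ be the direct sum of the finitely many bundles $\bigwedge^qJ^{r+1}$ that occur in Step 1. By Grauert's theorem $\pi_*\mathcal J$ is coherent. Choose $m$ such that $K_B^m$ is very ample and $\pi_*\mathcal J\otimes K_B^m$ is globally generated.

The bundle $\pi^*K_B^m$ is a subbundle of the natural bundle $\mathcal P=(\Omega_M^{\dim B})^{\otimes m}$. View a basis $(s_i)$ of $H^0(B,K_B^m)$ as sections of $\mathcal P$. View a basis $(\psi_j)$ of $H^0(B,\pi_*\mathcal J\otimes K_B^m)$ as sections of $\mathcal J\otimes\mathcal P$. Then
$$\phi=\big((s_i),(\psi_j)\big)$$
is a global holomorphic structure of affine type, of order $r+1$.

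Let $f$ fix a point $x$ and satisfy $f^*\phi\equiv\phi$. All congruences are modulo $\mathfrak m_x^{l+1}$. Say $s_0(x)\ne0$, and near $x$ write $s_i=y_is_0$ and $\psi_j=\chi_j\otimes s_0$. Then
$$y_i\circ f\equiv y_i,\qquad f^*\chi_j\equiv\chi_j.$$
The $y_i$ include local coordinates on $B$. So $h\circ\pi\circ f\equiv h\circ\pi$ for every holomorphic germ $h$ at $\pi(x)$.

Choose a ball $\Delta$ of the cover containing $\pi(x)$. By global generation, near $x$ we have $w_\Delta=\sum(h_j\circ\pi)\chi_j$ for some germs $h_j$. Hence $f^*w_\Delta\equiv w_\Delta$.

By Step 2, elements of $\mathrm{Is}^l_x(\phi)$ are determined by their $r$-jets, for every $x$ and every $l\ge0$. In particular $\mathrm{Is}^{l+1}_x\to\mathrm{Is}^l_x$ is injective. ∎

### 6.2. Simply connected torus fibrations

We use the Blanchard–Calabi–Sommese families of tori (see [Ca], and [Fe] for a related way of making the canonical bundle trivial). We twist them to kill the fundamental group, as one does for principal torus bundles [Ho].

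Write $\mathbb P^3$ for the space of lines $\ell\subset\mathbb C^4$. The three-dimensional subspaces $\ell\wedge\mathbb C^4\subset\bigwedge^2\mathbb C^4$ are isotropic for the nondegenerate quadratic form given by the wedge product. Identify this quadratic space with $(\mathbb C^6,\sum z_i^2)$. Then these subspaces contain no nonzero real vector. They form a subbundle $F_0\subset\mathcal O_{\mathbb P^3}^6$ with quotient
$$E_0=\textstyle\bigwedge^2(\mathcal O^4/\mathcal O(-1))\cong\Omega^1_{\mathbb P^3}(2),\qquad \det E_0=\mathcal O(2).$$

**Lemma 6.2.** *Let $g\ge3$. Let $B$ be a simply connected smooth projective surface and $h:B\to\mathbb P^3$ a morphism with $K_B\cong h^*\mathcal O(2)$. Let $L_1,\dots,L_{2g}$ be line bundles whose Chern classes form part of a basis of $H^2(B,\mathbb Z)$. Then there is a proper holomorphic submersion $\pi:M\to B$ in $g$-dimensional tori such that $M$ is simply connected and $K_M$ is trivial. Its vertical tangent bundle is $\pi^*E$, where $E=h^*E_0\oplus\mathcal O^{g-3}$.*

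*Proof.* Let $F\subset\mathcal O_B^{2g}$ be the direct sum of $h^*F_0$ and $g-3$ copies of the constant line $\mathbb C(1,i)\subset\mathbb C^2$. Its quotient is $E$, and $\mathbb C^{2g}=\mathbb R^{2g}\oplus F_b$ for every $b$.

Let $P=L_1^\times\times_B\dots\times_BL_{2g}^\times$, where $L^\times$ denotes the complement of the zero section. This is a holomorphic principal bundle with group $\mathbb T=\mathbb C^{2g}/\mathbb Z^{2g}$. Define $M$ by dividing each fibre $P_b$ by the translation action of $F_b$.

Over an open set on which $P$ is trivial, $M$ is the holomorphic family of compact tori $E/\mathbb Z^{2g}$. The transition maps are translations by holomorphic sections. So $M$ is a compact complex manifold with vertical tangent bundle $\pi^*E$, and
$$K_M=\pi^*(K_B\otimes\det E^*)\cong\mathcal O_M.$$

The map $P\to M$ is a fibre bundle with contractible fibres, so $\pi_1(M)=\pi_1(P)$. By the homotopy sequence of $P\to B$, this group is the cokernel of
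$$(c_1(L_i))_i:\ \pi_2(B)=H_2(B,\mathbb Z)\longrightarrow\mathbb Z^{2g}.$$
That map is onto by hypothesis. ∎

### 6.3. Proof of Theorem C

Put $g=n-2\ge3$. Let $B\subset\mathbb P^3$ be the Fermat surface
$$x_0^{2g}+x_2^{2g}=x_1^{2g}+x_3^{2g}.$$
It is simply connected, and $K_B=\mathcal O_B(2g-4)$ is ample. We have $K_B\cong h^*\mathcal O(2)$ for $h=(x_0^{g-2}:\dots:x_3^{g-2})$.

The $2g$ lines $\{x_0=\zeta x_1,\ x_2=\zeta x_3\}$ with $\zeta^{2g}=1$ lie on $B$. They are pairwise disjoint and have self-intersection $2-2g\neq 0$, so their classes are independent. The saturation of their span in $H^2(B,\mathbb Z)$ consists of $(1,1)$-classes. A basis of it provides the bundles $L_i$.

Lemma 6.2 gives a simply connected $n$-fold $M$ with trivial canonical bundle. Proposition 6.1 gives a rigid holomorphic structure of affine type on $M$.

Since $H^0(B,TB)=0$ and $E$ is globally generated, the global vector fields span exactly the vertical bundle. By Corollary 3.3(a) and (d), $a(M)=2$.

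For $n=5$, $B$ is a sextic and $H^0(M,TM)=H^0(B,\Omega^1_{\mathbb P^3}(2)|_B)$. Both $H^0$ and $H^1$ of $\Omega^1_{\mathbb P^3}(-4)$ vanish. So this space equals $H^0(\mathbb P^3,\Omega^1(2))\cong\mathbb C^6$. Theorem A(4) then gives $h^0(\Omega^1_M)=0$. ∎

## 7. The cover in Theorem A(4) is necessary

**Proposition 7.1.** *There is a compact complex sixfold with trivial canonical bundle, finite fundamental group and a rigid holomorphic structure of affine type, which has no nonzero holomorphic vector field or one-form.*

*Proof.* Let $B\subset\mathbb P^7$ be defined by the five equations
$$\sum_{j=0}^7(j+1)^ix_j^2=0,\qquad 0\le i\le4.$$
All maximal minors of the coefficient matrix are nonzero. So every point of $B$ has at least six nonzero coordinates, and $B$ is a smooth complete intersection surface. It is simply connected, with $K_B=\mathcal O_B(2)$.

The involution $\iota$ that changes the signs of $x_4,\dots,x_7$ acts freely on $B$. The map $h=(x_0:\dots:x_3)$ is an $\iota$-invariant morphism. The residue isomorphism $K_B\cong h^*\mathcal O(2)$ is $\iota$-equivariant, because $\iota$ fixes the equations and has determinant $1$.

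*Anti-invariant line bundles.* For each four-element set $I$ of indices, eliminating the other variables gives a relation $\sum_{j\in I}a_jx_j^2=0$ with all $a_j\ne0$. So $B$ maps finitely onto a smooth quadric surface. The difference of its two rulings pulls back to a nonzero divisor class.

A reflection exchanges the rulings. Hence the sign change $(\epsilon_j)\in\{\pm1\}^8$ acts on this class by $\prod_{j\in I}\epsilon_j$. These characters are distinct, so the classes are independent, and $32$ of them are anti-invariant under $\iota$. The anti-invariant divisor classes form a primitive sublattice of $H^2(B,\mathbb Z)$. We can therefore apply Lemma 6.2 with $g=4$ and $\iota^*L_i\cong L_i^{-1}$, obtaining a simply connected sixfold $M$.

*The quotient.* The isomorphisms $\iota^*L_i\cong L_i^{-1}$ lift $\iota$ to a map $\tilde\iota:P\to P$ satisfying $\tilde\iota(y+v)=\tilde\iota(y)-v$ for $v\in\mathbb T$. Its square is translation by a holomorphic map $B\to\mathbb T$, hence by a constant $c$. Since $\tilde\iota^2$ commutes with $\tilde\iota$, we have $2c=0$.

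As $F_{\iota b}=F_b$, the map $\tilde\iota$ descends to $M$. It generates a group $\Gamma$ of order $2$ or $4$ acting freely. It acts on the rank-four bundle $E$ by $-1$ times the tautological lift of $\iota$, so it preserves the holomorphic volume form. Thus $M/\Gamma$ has trivial canonical bundle and fundamental group $\Gamma$. Proposition 6.1 applies to $M/\Gamma\to B/\iota$.

*Vector fields and forms.* We have $H^0(M,TM)=H^0(B,h^*E_0)\oplus\mathbb C$. By the Euler sequence, a section of $h^*E_0$ is a tuple $(l_0,\dots,l_3)$ of linear forms such that $\sum x_il_i$ vanishes on $B$. The quadrics containing $B$ are diagonal, so the $l_i$ involve only $x_0,\dots,x_3$.

Hence $\tilde\iota$ acts by $-1$ on $H^0(M,TM)$, and no nonzero vector field descends. If $\theta$ is an invariant holomorphic one-form, then for every holomorphic vector field $X$ the constant $\theta(X)$ equals its negative. So $\theta=0$ by Corollary 3.3(c). ∎
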